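# Explicit Measurements for Low Rank Matrix Recovery at a Nearly Optimal Rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nuclear norm minimization recovers every $n\times n$ matrix of rank $r$ from $O(nr)$ random linear measurements. The conditions on the measurement map that guarantee recovery are well understood, but maps that satisfy them at anything close to this rate have so far been obtained only by random choice.

We give a deterministic polynomial time construction of $O(nr\log^{C}(2n/r))$ rank one measurements for which nuclear norm minimization recovers every matrix of rank at most $r$. No incoherence or positivity is assumed, and recovery is robust to noise and to imperfect low rank. We also construct maps whose spherical section constant is optimal up to logarithmic factors. Both results come from an explicit frame in which every low dimensional subspace has a nearly flat representation.

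## I. Introduction

Recht, Fazel and Parrilo [2] showed that nuclear norm minimization recovers low rank matrices when the measurement map has the Restricted Isometry Property (RIP). Candès and Plan [3] proved that $O(nr)$ Gaussian measurements suffice, which is the optimal order. Weaker conditions, stated in terms of the null space, are the Null Space Property [4] and the Spherical Section Property (SSP) [5]. Oymak, Mohan, Fazel and Hassibi [1] then showed that such conditions pass from sparse vectors to low rank matrices with no loss in the constants.

This leaves the problem of producing a map that satisfies the conditions. The known examples with a nearly optimal number of measurements, including Pauli and rank one measurements [6], [7], are random. The lack of deterministic ones is noted in [8, Sec. 6]. For vectors, expanders and extractors give explicit sensing matrices [9] and explicit almost Euclidean subspaces [10], [11]. The transfer principle of [1] does not carry these constructions over, because it requires the vector condition to hold in every pair of singular bases at once.

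Several partial answers are known. Khajehnejad, Oymak and Hassibi [12] proposed a matrix analogue of expanders and proved its existence. Forbes and Shpilka [13] gave $O(nr)$ explicit measurements with an algebraic decoder for exact data. Explicit measurements are also known for positive semidefinite matrices [14], and sampling entries along an expander works for incoherent matrices [15], [16].

For general matrices, one can combine expander sampling with the subspaces of [10], [11] to bound the largest singular value of each matrix in the null space. This leads to $n^{1+o(1)}r^2$ measurements. Arguments of this kind stop at rank about $\sqrt n$: every matrix subspace of dimension at least $n^2/2$ contains a nonzero $W$ with $\sigma_1(W)\ge\|W\|_\star/\sqrt{2n}$, namely the projection of a suitable matrix unit.

In this paper we construct, for every $1\le r\le n$, an explicit map with
$$m\le C\,nr\log^{C}(2n/r)$$
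rank one measurements that has the robust null space property of order $r$ (see the Main Theorem). Any recovery method needs $m\ge nr$. The overhead depends only on $n/r$, so any fixed fraction of the $n^2$ measurements suffices for all ranks up to a constant times $n$. With $O(nr\log^C(2n))$ measurements we also obtain spherical section constant at least $r$, and hence error bounds in the Frobenius norm. To our knowledge, no earlier deterministic construction gave such guarantees with $m$ nearly linear in $nr$.

The proof applies the expander sampling of [15], [16] to blocks, after passing to a frame in which every subspace is nearly incoherent. This frame gives a subspace version of Kashin's representations [17]. Related objects are quantum-to-classical extractors [19] and robust subspace designs [20]. Like Indyk [10] and Fawzi, Hayden and Sen [18], we alternate seeded permutations with Hadamard transforms. In those works each round needs a fresh seed, which multiplies the redundancy. Here each round produces the seed for the next one, in the spirit of block source extraction [21].

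The seeded permutations are supplied by our Key Lemma. It is a dual, matrix valued form of Trevisan's extractor [22], [23], which is known to withstand quantum side information [24]. Connections between extraction and lossless compression also appear in [25], [26]. We give a direct proof by entropy.

## II. Basic Definitions and Notation

The singular values of $X$ are $\sigma_1(X)\ge\sigma_2(X)\ge\cdots$, extended by zeros. We write $X^r$ for the sum of the first $r$ terms of its singular value decomposition and $X^*$ for its adjoint. The operator, Frobenius, nuclear and Schatten-$p$ norms are $\|X\|$, $\|X\|_F$, $\|X\|_\star$ and $\|X\|_{(p)}$, and $\langle X,Y\rangle=\operatorname{Tr}X^*Y$. The symbol $\mathbb E$ denotes a uniform average, $\log$ is to base 2, and $C$ denotes absolute constants that may change from line to line.

An object is *explicit* if a deterministic algorithm computes it in time polynomial in its size and in the number of bits of precision. We treat square matrices. Rectangular ones can be padded with zeros to size $n=\max(n_1,n_2)$.

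Let $\mathcal A:\mathbb R^{n\times n}\to\mathbb R^m$ be linear, with null space $\mathcal N(\mathcal A)$. Given $\mathbf y=\mathcal A(X_0)+\mathbf z$ with $\|\mathbf z\|_2\le\epsilon$, we consider the program
$$\text{minimize }\|X\|_\star\quad\text{subject to }\|\mathcal A(X)-\mathbf y\|_2\le\epsilon. \tag{1}$$
Following [1], $\hat X$ is *as good as* $X_0$ if it is feasible and $\|\hat X\|_\star\le\|X_0\|_\star$. Every solution of (1) has this property.

**Definition: Spherical section constant.** $\Delta(\mathcal A)$ is the infimum of $\|W\|_\star^2/\|W\|_F^2$ over nonzero $W\in\mathcal N(\mathcal A)$.

The remaining definitions are used in the construction. Fix an odd integer $b\ge1$. An *array* on a finite set $\Omega$ is a family $A=(A_x)_{x\in\Omega}$ of complex $b\times b$ matrices. We identify it with the $|\Omega|b\times b$ matrix obtained by stacking its blocks, and put $\|A\|_{\max}=\max_x\|A_x\|$.

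Let $\mathcal M(\Omega)$ be the algebra of families $R=(Q_x\oplus P_x)_{x\in\Omega}$ with $Q_x,P_x\in\mathbb C^{b\times b}$. We regard $R$ as a block diagonal matrix, so trace, rank and norms have their usual meaning. All projections are orthogonal.

**Definition: Support and density.** A projection $R\in\mathcal M(\Omega)$ *supports* $A$ if $A_x=Q_xA_xP_x$ for all $x$. The *mean* and *density* of $R\in\mathcal M(\Omega)$ are
$$\bar R=\big(b^{-1}\mathbb E_x\operatorname{Tr}Q_x\big)I\oplus\mathbb E_xP_x,\qquad \operatorname{dens}(R)=\|\bar R\|.$$

Let $E_0R$ be the constant family with value $\bar R$. The map $E_0$ preserves positivity and is a projection on the Hilbert space $(\mathcal M(\Omega),\|\cdot\|_F)$.

**Definition: Shuffle.** A shuffle $\varphi$ of $\Omega$ consists of a permutation $\pi$ of $\Omega$ and $b\times b$ unitaries $O_x$. It acts by
$$(\varphi A)_{\pi(x)}=O_xA_x,\qquad(\varphi R)_{\pi(x)}=O_xQ_xO_x^*\oplus P_x.$$

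On arrays, a shuffle is left multiplication by a unitary matrix. On $\mathcal M(\Omega)$, it is a trace preserving automorphism with $\varphi E_0=E_0\varphi=E_0$. If $R$ supports $A$, then $\varphi R$ supports $\varphi A$.

Finally, let $\Omega=\mathbb F_2^k$ and $T\in\mathcal M(\Omega)$. We write $(T^c)_x=T_{x+c}$ for the translate by $c$. For a subspace $V\subseteq\mathbb F_2^k$, put $E_VT=\mathbb E_{c\in V}T^c$.

## III. Key Observations

### A. Standard tools

**Lemma 1. (Expanding shuffles)** *For integers $k\ge0$ and $a\ge1$, there is an explicit list of $2^{42a}$ shuffles of $\mathbb F_2^k$ whose average $\mathcal T$ satisfies $\|\mathcal T-E_0\|\le2^{-a}$ as an operator on $(\mathcal M(\mathbb F_2^k),\|\cdot\|_F)$.*

*Proof.* Let $\lambda=5\sqrt2/8$. For every $N$, the average of the eight Margulis permutations of $\mathbb Z_N^2$ has norm at most $\lambda$ on functions of mean zero [27, Sec. 8]. Identify $\mathbb F_2^k$, as a set, with $\mathbb Z_N^2$ or $\mathbb Z_N^2\times\mathbb F_2$. In the first case list each permutation twice, and in the second pair it with both translations of $\mathbb F_2$. This gives 16 permutations with the same bound.

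For odd $b$, Gross and Eisert [28] give eight explicit unitaries whose average conjugation has norm at most $\lambda$ on traceless $b\times b$ matrices. Each of the 128 pairs of a permutation and a unitary defines a shuffle.

Their average is a tensor product of two self-adjoint maps. The first fixes the constant functions, the second fixes $\mathbb CI\oplus\mathbb C^{b\times b}$, and each has norm at most $\lambda$ on the orthogonal complement. The average is therefore within $\lambda$ of $E_0$. Take all words of length $6a$ and use $\lambda^6<1/2$. ∎

**Lemma 2.** ([29]) **(Small bias)** *For $M,l\ge1$ there is an explicit map $c:\mathbb F_2^{2l}\to\mathbb F_2^M$ with $|\mathbb E_s(-1)^{y\cdot c(s)}|\le M2^{-l}$ for every $y\ne0$.*

**Lemma 3.** ([30], [31]) **(Bipartite Ramanujan multigraphs)** *For $K\ge1$ and $d\ge3$, one can compute deterministically, in time polynomial in $K$ and $d$, a $K\times K$ nonnegative integer matrix $\Gamma$ with row and column sums $d$ and $\|\Gamma-(d/K)J\|\le2\sqrt d$. Here $J$ is the all ones matrix.*

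For $T\succeq0$ in $\mathcal M(\mathbb F_2^k)$, define
$$H(T)=-\operatorname{Tr}T\ln T,\qquad g_c(T)=H\big(\tfrac12(T+T^c)\big)-H(T).$$

**Lemma 4. (Entropy gain)** *For every $c$ and every subspace $V$,*
$$g_c(T)\ge g_c(E_VT),\qquad g_c(T)\ge(\ln2)\operatorname{Tr}T-\big\langle\sqrt T,(\sqrt T)^c\big\rangle .$$

*Proof.* Let $S=(T+T^c)/2$. Since $S^c=S$, we have $g_c(T)=\operatorname{Tr}T(\ln T-\ln S)$. This is a relative entropy, which is jointly convex [32]. Thus $g_c$ is convex and translation invariant, and the first inequality follows.

For the second, assume $\operatorname{Tr}T=1$ by homogeneity. Let $(t_i,u_i)$ and $(s_j,v_j)$ be orthonormal eigensystems of $T$ and $S$. Jensen's inequality for the probability weights $t_i|u_i^*v_j|^2$ gives $g_c(T)\ge-2\ln\langle\sqrt T,\sqrt S\rangle$. Put $\beta=\langle\sqrt T,(\sqrt T)^c\rangle$. Invariance of $\sqrt S$ and Cauchy–Schwarz give
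$$\langle\sqrt T,\sqrt S\rangle^2\le\big\|\tfrac12(\sqrt T+(\sqrt T)^c)\big\|_F^2=\tfrac12(1+\beta).$$
Hence $g_c(T)\ge\ln2-\ln(1+\beta)\ge\ln2-\beta$. ∎

### B. Making supports nearly orthogonal

We first show that, after a shuffle, a projection of small density mostly has small averages on the cosets of a fixed subspace.

**Lemma 5. (Localization)** *Let $a\ge1$, $1\le D\le2^a$ and $k\ge168a$ be integers, and put $\theta=2^{-a}$. Write $\mathbb F_2^k=G\times\Omega'$ with $G=\mathbb F_2^{168a}$. There are $D$ explicit shuffles $\varphi_\xi$ with the following property. Let $R$ be a projection with $\operatorname{dens}(R)\le\theta^4$. Put $R_\xi=\varphi_\xi R$, and let $p_\xi$ be the spectral projection of $E_GR_\xi$ for $(\theta,\infty)$. Then*
$$\mathbb E_\xi\operatorname{Tr}(p_\xi R_\xi)\le2D^{-1/2}\operatorname{Tr}R.$$

*Proof.* Let $q=2^{84a}$ and identify $G$ with $\mathbb F_q^2$. Lemma 1 gives shuffles $(\alpha_u)_{u\in\mathbb F_q}$ of $\Omega'$ whose average satisfies $\|\mathcal T-E_0\|\le\theta^2$. Let $\xi$ range over $D$ distinct elements of $\mathbb F_q$. Define $\varphi_\xi$ to act on the slice $\{(g_1,g_2)\}\times\Omega'$ by $\alpha_{g_1+\xi g_2}$.

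Since $p_\xi\preceq\theta^{-1}E_GR_\xi$, we have
$$\operatorname{Tr}p_\xi\le\theta^{-1}\operatorname{Tr}R,\qquad\operatorname{dens}(p_\xi)\le\theta^3.$$
Also $p_\xi$ is $G$-invariant, so all its slices equal one element $\check p_\xi\in\mathcal M(\Omega')$.

Put $\tilde p_\xi=\varphi_\xi^{-1}p_\xi$. For $\xi\ne\xi'$, the pair $(g_1+\xi g_2,g_1+\xi'g_2)$ runs once over $\mathbb F_q^2$. Using $\mathcal T\mathcal T^*=E_0+(\mathcal T-E_0)(\mathcal T-E_0)^*$, we get
$$\begin{aligned}\|\tilde p_\xi\tilde p_{\xi'}\|_F^2=\langle\tilde p_\xi,\tilde p_{\xi'}\rangle&=|G|\,\langle\mathcal T^*\check p_\xi,\mathcal T^*\check p_{\xi'}\rangle\\&\le\operatorname{dens}(p_\xi)\operatorname{Tr}p_{\xi'}+\theta^4\|p_\xi\|_F\|p_{\xi'}\|_F\le2\theta^2\operatorname{Tr}R.\end{aligned}$$
Therefore $|\operatorname{Tr}(R\tilde p_\xi\tilde p_{\xi'})|\le\sqrt2\,\theta\operatorname{Tr}R$. With $\Sigma=\sum_\xi\tilde p_\xi$, this gives
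$$\|\Sigma R\|_F^2\le(D+\sqrt2\,\theta D^2)\operatorname{Tr}R\le4D\operatorname{Tr}R.$$
Finally, $\sum_\xi\operatorname{Tr}(p_\xi R_\xi)=\langle R,\Sigma R\rangle\le2\sqrt D\operatorname{Tr}R$. ∎

**Definition: Design.** Let $\ell\ge9$ be an integer and $t=2^\ell$. A *design* consists of sets $S_1,\dots,S_h\subseteq\{1,\dots,w_0\}$, each of size $30\ell$, and an integer $0\le v<t$ such that
$$\sum_{i'<i}2^{|S_i\cap S_{i'}|}\le v\quad\text{for every }i.$$
We associate with it the numbers $a=v+26\ell$ and $w=w_0+26\ell$.

These are the weak designs of [23]. Note that $h\le v+1\le\min(t,a)$ and $168a\le t^2$.

The next lemma sums the blocks of a projection in groups of $2^h$ and shows that the result is nearly a projection. The seed has length $w$, which can be much smaller than $h$.

**Lemma 6. (Key Lemma)** *Fix a design and let $k\ge168a$. There are explicit shuffles $(\psi_s)_{s\in\mathbb F_2^w}$ of $\mathbb F_2^k=\mathbb F_2^{k-h}\times\mathbb F_2^h$ with the following property. For a projection $R$ with $\operatorname{dens}(R)\le2^{-4a}$, define $\Phi\in\mathcal M(\mathbb F_2^w\times\mathbb F_2^{k-h})$ by*
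$$\Phi_{s,y}=\sum_{z\in\mathbb F_2^h}(\psi_sR)_{y,z}.$$
*Let $R'$ be the spectral projection of $\Phi$ for $[e^{-1/t},e^{1/t}]$. Then*
$$\operatorname{Tr}\Phi(I-R')\le18\,t^{-10}\,2^w\operatorname{Tr}R. \tag{2}$$

*Proof.* Apply Lemma 5 with $D=t^{26}$, and keep its notation. Lemma 2 gives $c:\mathbb F_2^{30\ell}\to G$ with bias at most $168a\,t^{-15}\le t^{-13}$.

Write $s=(\xi,s')$, where $\xi$ takes $26\ell$ bits and $s'\in\mathbb F_2^{w_0}$. Put $c_i=c(s'|_{S_i})$ and $Z_i=\operatorname{span}(c_1,\dots,c_i)$, with $Z_0=\{0\}$. Extend $Z_h$, by a fixed rule, to a subspace $Z\subseteq G$ of dimension exactly $h$. Let $\psi_s$ be $\varphi_\xi$ followed by a linear change of coordinates that sends $Z$ to $\{0\}\times\mathbb F_2^h$.

*Step 1: Square roots of averages.* Let $V\subseteq G$ be any subspace of dimension at most $v$. Put $T=E_VR_\xi$ and $Y=E_G\sqrt T$. We claim that
$$\|Y\|_F^2\le2\operatorname{Tr}(p_\xi R_\xi)+t^{-13}\operatorname{Tr}R. \tag{3}$$
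Write $p=p_\xi$ and $p^\perp=I-p$. As $Y$ is Hermitian, $\|Y\|_F^2\le2\|pY\|_F^2+\|p^\perp Yp^\perp\|_F^2$. As $p$ is $G$-invariant,
$$\|pY\|_F^2=\|E_G(p\sqrt T)\|_F^2\le\operatorname{Tr}(pT)=\operatorname{Tr}(pR_\xi).$$
Let $\Pi$ be the projection onto the range of $T$. Then $\operatorname{Tr}\Pi\le2^v\operatorname{Tr}R$, and $\sqrt T\preceq T/(2\lambda)+\lambda\Pi/2$ for every $\lambda>0$. The definition of $p$ gives $\|p^\perp E_GT\|_F^2\le\theta\operatorname{Tr}R$. The Frobenius norm is monotone on positive matrices, so
$$\|p^\perp Yp^\perp\|_F\le\Big(\frac{\sqrt\theta}{2\lambda}+\frac{\lambda2^{v/2}}2\Big)\sqrt{\operatorname{Tr}R}.$$
The minimum of the bracket over $\lambda$ is $(\theta2^v)^{1/4}=t^{-13/2}$. This proves (3).

*Step 2: Each $c_i$ adds nearly one bit of entropy.* Fix $i$, $\xi$, and the bits of $s'$ outside $S_i$. For $i'<i$, the vector $c_{i'}$ then takes at most $2^{|S_i\cap S_{i'}|}$ values. Let $V$ be the span of all these values. It has dimension at most $v$, contains $Z_{i-1}$, and does not depend on $s'|_{S_i}$.

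With $T=E_VR_\xi$, Lemma 4 gives
$$H(E_{Z_i}R_\xi)-H(E_{Z_{i-1}}R_\xi)\ge g_{c_i}(T)\ge(\ln2)\operatorname{Tr}R-\big\langle\sqrt T,(\sqrt T)^{c_i}\big\rangle.$$
Expand $\sqrt T$ in the characters of $G$. By the bias bound, the last inner product has average at most $\|E_G\sqrt T\|_F^2+t^{-13}\operatorname{Tr}R$ over $s'|_{S_i}$. By (3) and Lemma 5, its average over all of $s$ is at most $6t^{-13}\operatorname{Tr}R$.

Now sum over $i\le h\le t$. We have $H(R_\xi)=0$, and $H(E_ZR_\xi)\ge H(E_{Z_h}R_\xi)$ by concavity. Thus
$$\mathbb E_sH(E_ZR_\xi)\ge(h\ln2-6t^{-12})\operatorname{Tr}R.$$
On the coset of $Z$ labeled by $y$, the family $E_ZR_\xi$ equals $2^{-h}\Phi_{s,y}$. Hence $H(E_ZR_\xi)=(h\ln2)\operatorname{Tr}R-\sum_y\operatorname{Tr}\Phi_{s,y}\ln\Phi_{s,y}$, and
$$\operatorname{Tr}\Phi\ln\Phi\le6t^{-12}\,2^w\operatorname{Tr}R. \tag{4}$$

*Step 3: From entropy to eigenvalues.* Each block of $\Phi$ is a sum of projections, so $\operatorname{rank}\Phi\le\operatorname{Tr}\Phi=2^w\operatorname{Tr}R$. Summing over the nonzero eigenvalues $\lambda$ of $\Phi$, we obtain
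$$\sum_\lambda(\lambda\ln\lambda-\lambda+1)\le\operatorname{Tr}\Phi\ln\Phi.$$
With $u=\ln\lambda$, a summand equals $\lambda(u-1+e^{-u})$. It is nonnegative, and it is at least $\lambda/(3t^2)$ when $|u|>1/t$. Together with (4), this gives (2). ∎

### C. Flattening arrays

Suppose the blocks in a group have orthogonal row spaces and orthogonal column spaces. A Hadamard transform across the group then lowers their norms, and all output blocks lie in one common support. The Key Lemma depends only on supports, so the output index can serve as a new seed. The following definition keeps track of this.

**Definition: Type.** An array $A$ on $\mathbb F_2^u\times\mathbb F_2^k$ has *type* $(\gamma,\delta,\mu)$ if a single projection $R\in\mathcal M(\mathbb F_2^k)$ supports all $2^u$ slices $(A_{\omega,x})_x$, and
$$\|A\|_{\max}\le\gamma,\qquad\operatorname{dens}(R)\le\delta,\qquad\gamma^22^u\operatorname{Tr}R\le\mu.$$
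We call the first $u$ bits the *reserve* and the other $k$ bits *active*.

**Lemma 7. (One round)** *Fix a design, and let $u\ge w$ and $k\ge168a$. There is an explicit unitary matrix $O$, taking arrays on $\mathbb F_2^u\times\mathbb F_2^k$ to arrays on $\mathbb F_2^{u-w+h}\times\mathbb F_2^{k+w-h}$, with the following property. If $A$ has type $(\gamma,\delta,\mu)$ with $\delta\le2^{-4a}$, then $OA$ is within Frobenius distance $5t^{-5}\sqrt\mu$ of an array of type*
$$\big(e^{1/t}2^{-h/2}\gamma,\ \ e^{1/t}2^h\delta,\ \ e^{2/t}\mu\big).$$

*Proof.* Write the reserve index as $(\omega,s)$ with $s\in\mathbb F_2^w$. Apply $\psi_s$ to the slice $(\omega,s)$, and call the resulting blocks $B_{\omega,s,y,z}$. Define
$$(OA)_{(\omega,\zeta),(s,y)}=2^{-h/2}\sum_z(-1)^{\zeta\cdot z}B_{\omega,s,y,z},\qquad\zeta\in\mathbb F_2^h.$$
The new reserve index is $(\omega,\zeta)$ and the new active index is $(s,y)$. The unitary $O$ does not depend on $A$.

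Let $R$ witness the type of $A$, and take $\Phi$ and $R'=(Q'_{s,y}\oplus P'_{s,y})$ from Lemma 6. Obtain $A'$ from $OA$ by multiplying each block on the left by $Q'_{s,y}$ and on the right by $P'_{s,y}$. Then $R'$ supports every slice of $A'$.

Fix $\omega,s,y$, suppress them from the notation, and write $(\psi_sR)_{y,z}=Q_z\oplus P_z$. The matrix $Q'(\sum_z\pm B_z)P'$ is the product of the block row $(Q'Q_z)_z$, the block diagonal matrix $\operatorname{diag}(\pm B_z)$, and the block column $(P_zP')_z$. The row has squared norm $\|Q'(\sum_zQ_z)Q'\|\le e^{1/t}$, and the same bound holds for the column. Hence $\|A'\|_{\max}\le e^{1/t}2^{-h/2}\gamma$.

Since $R'\preceq e^{1/t}\Phi$ and $\bar\Phi=2^h\bar R$, we have $\operatorname{dens}(R')\le e^{1/t}2^h\delta$. The third parameter of the type follows from $\operatorname{Tr}R'\le\operatorname{rank}\Phi\le2^w\operatorname{Tr}R$.

For the error, note that
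$$\|B_z-Q'B_zP'\|_F^2\le\gamma^2\big(\operatorname{Tr}Q_z(I-Q')+\operatorname{Tr}P_z(I-P')\big).$$
Parseval's identity in $z$ and (2) now give
$$\|OA-A'\|_F^2\le\gamma^22^{u-w}\operatorname{Tr}\Phi(I-R')\le18t^{-10}\mu. \qquad ∎$$

**Lemma 8. (One scale)** *There is an absolute constant $j_0$ with the following property. For $j_0\le j\le k$, there is an explicit isometry $F^{(j)}:\mathbb C^{2^kb}\to\mathbb C^{2^{k+w}b}$ with $2^w\le j^C$ such that, for every array $U$ on $\mathbb F_2^k$ of type $(\gamma,2^{-j},\mu)$ with empty reserve, some array $A$ satisfies*
$$\|A\|_{\max}\le e\,2^{-j/2}\gamma,\qquad\|F^{(j)}U-A\|_F\le14j^{-4}\sqrt\mu.$$

*Proof.* Let $\ell=\lceil\log j\rceil$ and $t=2^\ell$. We use two designs.

The *short* design consists of one set. It has $h=1$, $v=0$, $a=26\ell$ and seed length $56\ell$.

For the *long* design, greedily choose words of length $30\ell$ over an alphabet of size 1024, any two of which agree in fewer than $i=\lceil\ell/4\rceil$ positions. Each chosen word excludes a fraction at most
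$$\binom{30\ell}{i}1024^{-i}\le(120e/1024)^i\le t^{-1/4}$$
of all words. We can therefore choose $h=\lfloor t^{1/4}\rfloor$ words, in time polynomial in $t$. Their graphs are subsets of a set of size $30720\ell$, and they form a design with $v=\lfloor\sqrt t\rfloor$. Let $w=30746\ell$ denote its seed length. For large $j$ we have $h\ge2w$.

First map $U$ isometrically to $2^w$ copies of $2^{-w/2}U$. The result has $w$ reserve bits and type $(2^{-w/2}\gamma,2^{-j},\mu)$. Set a counter $\kappa=j$. Apply Lemma 7 with the long design as long as $\kappa\ge168a$, and then with the short design as long as $\kappa\ge168a$. Each round lowers $\kappa$ by $h$. Here $a$ and $h$ are those of the design in use. This schedule does not depend on $U$, and $F^{(j)}$ is the composition of all these maps.

In the analysis we replace the array, after each round, by the approximation from Lemma 7. We must check the hypotheses of that lemma.

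* Since $h\le a$, the counter stays positive and there are at most $j\le t$ rounds. The density parameter is thus at most $e2^{-\kappa}$, which is at most $2^{-4a}$ whenever a round begins.
* The number of active bits starts at $k\ge j$ and drops by at most $h$ per round. It is therefore at least $\kappa\ge168a$ whenever a round begins.
* The reserve starts at $w$, and each long round increases it by $h-w\ge h/2$. The long rounds end with $\kappa=O(\sqrt j)$, so the reserve then has at least $j/4$ bits. The short rounds consume $O(\sqrt j\log j)$ bits in total, which is less than $j/4$ for large $j$.

At the end, $\kappa<168\cdot26\ell\le w$. The final block norms are at most
$$e\,2^{-w/2}2^{-(j-\kappa)/2}\gamma\le e\,2^{-j/2}\gamma.$$
The third parameter of the type never exceeds $e^2\mu$. Since the rounds are unitary, their errors add up to at most $t\cdot5t^{-5}e\sqrt\mu\le14j^{-4}\sqrt\mu$. ∎

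Combining the scales gives the frame that we need.

**Theorem 1. (Flat representations of subspaces)** *Let $k\ge0$, let $b$ be odd, and put $N=2^kb$ and $\Lambda=(k+2)^C$. There is an explicit matrix $F$, obtained by stacking $K\le\Lambda2^k$ blocks $F_i\in\mathbb C^{b\times N}$, with $\|F_i\|\le1$ and $\|F\|^2\le\Lambda$, such that every $U\in\mathbb C^{N\times b}$ with $\|U\|\le1$ can be written as*
$$U=F^*A+U',\qquad\|A\|_{\max}^2\le\Lambda2^{-k},\qquad\|U'\|_{(6)}\le\tfrac1{60}b^{1/6}.$$

*Proof.* Choose a constant $j_1\ge j_0$ with $\sum_{j\ge j_1}4j^{-4/3}\le1/60$. Let $F$ be the stack of $I_N$ and the isometries $F^{(j)}$ for $j_1\le j\le k$. The bounds on $K$, $\|F_i\|$ and $\|F\|$ follow from Lemma 8.

View $U$ as an array on $\mathbb F_2^k$. For $j_1\le j\le k$, let $U^{(j)}_x$ be the part of the singular value decomposition of $U_x$ with squared singular values in $[2^{j-k},2^{j+1-k})$. The remainder $U^{(0)}=U-\sum_jU^{(j)}$ satisfies $\|U^{(0)}\|_{\max}^2\le2^{j_1-k}$.

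Fix $j$, and let $Q_x$ and $P_x$ project onto the ranges of $U_x^{(j)}$ and its adjoint. Since $U_x^{(j)}=Q_xU_x$, we have $\|U^{(j)}\|\le1$. Since $P_x\preceq2^{k-j}U_x^*U_x$ and $\sum_xU_x^*U_x\preceq I$, we have $\mathbb E_xP_x\preceq2^{-j}I$. Also $\operatorname{Tr}Q_x=\operatorname{Tr}P_x$. It follows that $U^{(j)}$ has type
$$\big(2^{(j+1-k)/2},\ 2^{-j},\ 4b\big).$$

Obtain $A^{(j)}$ from $F^{(j)}U^{(j)}$ by capping the singular values of every block at $4\cdot2^{-k/2}$. This is the nearest array, in Frobenius norm, whose blocks obey that bound. Since $e\sqrt2<4$, Lemma 8 shows that the difference $Z_j=F^{(j)}U^{(j)}-A^{(j)}$ has $\|Z_j\|_F\le28j^{-4}\sqrt b$.

Moreover, $Z_j$ is obtained from $F^{(j)}U^{(j)}$ by left multiplication with a block diagonal contraction, so $\|Z_j\|\le1$. Hence
$$\|Z_j\|_{(6)}\le\|Z_j\|^{2/3}\|Z_j\|_F^{1/3}\le4j^{-4/3}b^{1/6}.$$
Let $A$ be the stack of $U^{(0)}$ and the $A^{(j)}$. Then $U'=\sum_jF^{(j)*}Z_j$ satisfies the stated bound. ∎

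## IV. Main Result

The measurements consist of selected blocks of $FXF^*$. To absorb the remainder $U'$ in Theorem 1, we use a geometric sequence of block sizes. Smaller blocks are cheaper, so they can be measured more accurately.

**Theorem 2. (Main Theorem)** *Let $1\le r\le n$ and $0<\rho\le1$. A deterministic algorithm, running in time polynomial in $n$ and $1/\rho$, outputs rational vectors $\mathbf a_i,\mathbf b_i\in\mathbb R^n$ of Euclidean norm at most 1, for $1\le i\le m$, with*
$$m\le C\rho^{-2}\,nr\log^C(2n/r),$$
*such that the map $\mathcal A(W)=(\mathbf a_i^TW\mathbf b_i)_{i\le m}$ satisfies*
$$\|W^r\|_\star\le\rho\big(\|W\|_\star+\sqrt n\,\|\mathcal A(W)\|_2\big) \tag{5}$$
*for every real or complex $n\times n$ matrix $W$.*

*Proof.* We first construct a complex map $\mathcal B$ that satisfies (5).

*Step 1: Construction.* Let $b_0$ be the least power of 3 with $b_0\ge r$. For each $b\in\{1,3,9,\dots,b_0\}$, let $k\ge0$ be the least integer with $N=2^kb\ge n$. Then $N\le3n$. Pad $W$ with zeros to size $N\times N$. Take $F$, $K$ and $\Lambda$ from Theorem 1, and put
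$$\rho_b=\frac\rho4\Big(\frac br\Big)^{2/5},\qquad d=\big\lceil4\Lambda^6/\rho_b^2\big\rceil.$$
Take $\Gamma$ from Lemma 3. Let $\mathcal B_b(W)$ list the entries of $F_iWF_{i'}^*$, repeated $\Gamma_{ii'}$ times, for all $i,i'$. Let $\mathcal B$ be the concatenation of the maps $\mathcal B_b$.

The number of measurements in $\mathcal B_b$ is
$$Kdb^2\le3\Lambda nbd\le C\Lambda^7\rho^{-2}nr\,(b/r)^{1/5}.$$
For $b=3^{-i}b_0$, we have $b/r\le3^{1-i}$ and $k+2\le C(1+i)\log(2n/r)$. The series $\sum_i(1+i)^C3^{-i/5}$ converges, so the total number obeys the stated bound.

*Step 2: One block size.* Put $\nu=\|W\|_\star+\sqrt n\|\mathcal B(W)\|_2$. We claim that
$$\|W^b\|_\star\le\rho_b\,\nu+\tfrac1{20}b^{1/3}\|W^b\|_{(3/2)}. \tag{6}$$
Let $U,V\in\mathbb C^{N\times b}$ contain the first $b$ left and right singular vectors of $W$, so that $\|W^b\|_\star=\langle UV^*,W\rangle$. By Theorem 1, write $U=F^*A+U'$ and $V=F^*B+V'$. Then
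$$UV^*=F^*AB^*F+X',\qquad X'=U'V^*+UV'^*-U'V'^*.$$
By Hölder's inequality, each of the three terms of $X'$ has Schatten-3 norm at most $b^{1/3}/60$. Each also has rank at most $b$. The trace inequality of von Neumann therefore gives
$$|\langle X',W\rangle|\le\tfrac1{20}b^{1/3}\|W^b\|_{(3/2)}.$$

We approximate the main term by
$$Y=\frac Kd\sum_{i,i'}\Gamma_{ii'}\,F_i^*A_iB_{i'}^*F_{i'}.$$
The difference factors as
$$Y-F^*AB^*F=F^*\operatorname{diag}(A_i)\Big[\Big(\frac Kd\Gamma-J\Big)\otimes I_b\Big]\operatorname{diag}(B_i)^*F.$$
Its operator norm is at most $\Lambda\cdot\Lambda2^{-k}\cdot2K/\sqrt d\le2\Lambda^3/\sqrt d\le\rho_b$. Its inner product with $W$ is thus at most $\rho_b\|W\|_\star$ in absolute value.

Finally, $\|A_iB_{i'}^*\|_F\le\sqrt b\,\Lambda2^{-k}$ and $Kb\le3\Lambda n$. By Cauchy–Schwarz,
$$\begin{aligned}|\langle Y,W\rangle|&=\frac Kd\Big|\sum_{i,i'}\Gamma_{ii'}\langle A_iB_{i'}^*,F_iWF_{i'}^*\rangle\Big|\\&\le\Lambda^2\sqrt{Kb/d}\;\|\mathcal B_b(W)\|_2\le\rho_b\sqrt n\,\|\mathcal B(W)\|_2.\end{aligned}$$
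Adding the three estimates proves (6).

*Step 3: Absorbing the remainder.* Let
$$M=\max_{1\le s\le b_0}s^{-2/5}\|W^s\|_\star.$$
Then $\sigma_s(W)\le Ms^{-3/5}$ for $s\le b_0$. For $b\le b_0$, it follows that
$$\|W^b\|_{(3/2)}\le M\Big(\sum_{s\le b}s^{-9/10}\Big)^{2/3}\le5Mb^{1/15}.$$
Substituting in (6) gives $\|W^b\|_\star\le\frac14b^{2/5}(\rho r^{-2/5}\nu+M)$.

Every $s\le b_0$ satisfies $s\le b<3s$ for one of our block sizes, and $3^{2/5}<2$. Hence $M\le\frac12(\rho r^{-2/5}\nu+M)$. We conclude that $\|W^r\|_\star\le r^{2/5}M\le\rho\nu$.

*Step 4: Rational measurements.* Each coordinate of $\mathcal B(W)$ has the form $f^TWg$ with complex vectors of norm at most 1. Replace it by the four measurements formed from the real and imaginary parts of $f$ and $g$. The resulting map $\mathcal A'$, with $m$ coordinates, satisfies $\|\mathcal B(W)\|_2\le2\|\mathcal A'(W)\|_2$.

Approximate each vector within $1/(2\sqrt{nm})$ by a rational vector in the unit ball, and call the result $\mathcal A$. Then $\sqrt n\|\mathcal A'(W)-\mathcal A(W)\|_2\le\|W\|_\star$. It follows that $\nu\le3(\|W\|_\star+\sqrt n\|\mathcal A(W)\|_2)$. Running the construction with $\rho/3$ gives (5).

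The matrices $F^{(j)}$ are products of polynomially many explicit isometries of polynomial size. Together with Lemma 3, this gives the stated running time. ∎

### A. Application to null space based recovery

**Corollary 1. (Nuclear norm robustness)** *Suppose $\mathcal A$ satisfies (5) with $\rho=1/4$. For every $X_0$, every $\|\mathbf z\|_2\le\epsilon$, and every $\hat X$ as good as $X_0$,*
$$\|\hat X-X_0\|_\star\le4\|X_0-X_0^r\|_\star+2\sqrt n\,\epsilon. \tag{7}$$
*In particular, with $O(nr\log^C(2n/r))$ explicit measurements and $\epsilon=0$, every matrix of rank at most $r$ is the unique solution of (1).*

*Proof.* Put $W=\hat X-X_0$. The singular value inequality [1, Lemma 1] gives
$$\sum_i|\sigma_i(X_0)-\sigma_i(W)|\le\|X_0+W\|_\star\le\|X_0\|_\star.$$
Splitting the sum at $i=r$ yields $\|W\|_\star\le2\|W^r\|_\star+2\|X_0-X_0^r\|_\star$. Now apply (5) and $\|\mathcal A(W)\|_2\le2\epsilon$. ∎

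Since $x\log^C(2/x)\to0$ as $x\to0$, for every $\alpha>0$ there is $\beta>0$ such that $\alpha n^2$ explicit measurements recover all matrices of rank at most $\beta n$.

### B. Application to SSP based recovery

**Theorem 3. (Explicit spherical sections)** *For $1\le r\le n$, there is an explicit map $\mathcal A$ of the form in Theorem 2, with $m\le Cnr\log^C(2n)$, such that for all $W$,*
$$\|W\|_F\le r^{-1/2}\big(\|W\|_\star+\sqrt n\,\|\mathcal A(W)\|_2\big). \tag{8}$$
*In particular, $\Delta(\mathcal A)\ge r$. Moreover, every $\hat X$ as good as $X_0$ satisfies (7) and*
$$\|\hat X-X_0\|_F\le\frac4{\sqrt r}\|X_0-X_0^r\|_\star+4\sqrt{\frac nr}\,\epsilon. \tag{9}$$

*Proof.* Let $s$ range over the $L=\lfloor\log r\rfloor+1$ powers of 2 that are at most $r$. Concatenate the maps of Theorem 2 for rank $s$ and accuracy $\rho_s=\frac14\sqrt{s/(rL)}$. Each has at most $CnrL\log^C(2n)$ measurements.

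Put $\nu=\|W\|_\star+\sqrt n\|\mathcal A(W)\|_2$. Then $\sigma_s(W)\le\rho_s\nu/s$, and so
$$\|W^r\|_F^2\le\sum_ss\,\sigma_s(W)^2\le\frac{\nu^2}{16r}.$$
Thus $\|W^r\|_\star\le\nu/4$, and Corollary 1 gives (7). Also
$$\|W-W^r\|_F^2\le\sigma_r(W)\|W\|_\star\le\frac{\nu^2}{4r}.$$
Adding the last two displays proves (8). Applying (8) to $W=\hat X-X_0$ and using (7) proves (9). ∎

Both conclusions are optimal up to logarithmic factors. Every map with $n\le m\le n^2/2$ has $\Delta(\mathcal A)\le Cm/n$, by the Gelfand width estimate of [33].

For the noise term, suppose the $m$ measurement matrices have Frobenius norm at most 1. Then some matrix unit $X$ has $\|\mathcal A(X)\|_2\le\sqrt m/n$. No decoder can therefore guarantee an error of order smaller than $\epsilon n/\sqrt m$, which agrees with (9) up to logarithmic factors.

## V. Conclusions

The null space and spherical section conditions for low rank recovery can be met deterministically, at every rank, with a number of measurements that is optimal up to logarithmic factors. For the null space condition, the loss depends only on $n/r$.

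Two questions remain open. First, the exponent $C$ in our bounds is large, so the construction is of asymptotic rather than practical interest. Reaching $O(nr)$ would require a further idea, since Theorem 1 uses a separate isometry for each scale. Second, we do not obtain the RIP. Explicit restricted isometries remain far from optimal even for vectors [34].
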